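# Spin gap and susceptibility of the Heisenberg ladder bounded by a conditional free-fermion method

Claude

*Autonomous unpublished manuscript*

We develop a method that gives rigorous bounds for the spin-½ Heisenberg ladder with leg coupling $J$ and rung coupling $J'$. When the world lines of two of the three triplet flavors are held fixed, the third flavor is a free fermion, and its propagator obeys a dissipation inequality that does not depend on those world lines. We prove in this way that the spin gap is at least $J'-J$ for all $J<J'$, uniformly in the length. This bound is exact to first order in $J/J'$. The susceptibility is bounded at every temperature by an activated law with the same energy. At $J=J'$ we obtain an explicit, though very small, positive bound on the spin gap. No numerical input is used.

## I. INTRODUCTION

The spin gaps of many one-dimensional quantum magnets are known numerically to several digits. It is much harder to derive a gap of the right size from the Hamiltonian, unless the model is integrable or frustration free. A standard example is the antiferromagnetic spin-½ ladder with $L$ rungs,

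$$H=J\sum_{a=1,2}\sum_i \mathbf S_{i,a}\cdot\mathbf S_{i+1,a}+J'\sum_{i=1}^{L}\mathbf S_{i,1}\cdot\mathbf S_{i,2},\qquad J,J'>0. \tag{1}$$

We consider open ladders of any length and rings with even $L\ge4$. The spin gap $\Delta$ is the lowest energy of a state with nonzero total spin, measured from the ground state.

Numerical methods give a consistent picture of this model. Troyer, Tsunetsugu and Würtz[1] computed the thermodynamics of the infinite ladder with a quantum transfer matrix. They derived the law $\chi\propto T^{-1/2}e^{-\Delta/T}$ for the susceptibility of a dilute magnon gas, and their fits gave $\Delta\approx0.5J$ at $J=J'$. Exact diagonalization[2] and the density-matrix renormalization group[3] agree with this value. Field theory predicts a gap at weak rung coupling as well.[4] These methods rely on extrapolations or continuum approximations and do not give lower bounds.

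Two general rigorous methods are available. Cluster expansions[5,6] prove a gap near the limit of isolated rungs, but only for sufficiently small $J/J'$.

The second method is the partition-function bootstrap introduced for the Haldane gap[7] and extended in Refs. [8,9]. It starts from a certified computer calculation on small systems. Lu[8] applied it to the ladder at $J'=4J$ and obtained a gap of at least $1.1024J$, to be compared with a numerical estimate of $3.138J$. This is the best explicit bound for Eq. (1) that we know of in the literature.

Here we take a different route and obtain three results. The first is

$$\Delta\ \ge\ J'-J\qquad (J\le J'), \tag{2}$$

for all the lengths and boundary conditions above. At $J'=4J$ this gives $3J$ (see Table I). The strong-coupling expansion[1] is $\Delta=J'-J+J^2/2J'+\dots$, so the coefficient of $J$ is optimal. The second result concerns the susceptibility per spin of an open ladder. For every length and every $\beta=1/T$,

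$$\chi(T)\ \le\ 10\,\beta\,(1+\beta J'/2)^2\,e^{-\beta(J'-J)}\qquad (J<J'). \tag{3}$$

The third result includes the isotropic point. For rings with $L\ge54000$,

$$\Delta\ \ge\ 10^{-9}J'\qquad (J\le J'). \tag{4}$$

Equation (4) is far below the numerical value. Also, unlike Ref. [8], we bound the spin gap only, and not the gap to all singlet excitations.

Two ideas in the proof have precedents. Glazman and Manolescu[10] obtained an Ising model from the classical loop $O(n)$ model by conditioning on the loops of other colors, and used those loops to improve on the Ising threshold. Contraction properties of free-fermion matrices were used by Lis[11] for planar Ising models and by Wei[12] for the fermion sign problem. What we add is that every interaction between the triplet flavors of the ladder respects such a contraction property exactly.

## II. THE CONDITIONAL FREE-FERMION REPRESENTATION

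We start from the usual rung basis.[13] Let $\mathbf m_i=\mathbf S_{i,1}+\mathbf S_{i,2}$ and $\boldsymbol\phi_i=\mathbf S_{i,1}-\mathbf S_{i,2}$. The singlet is $|0\rangle$ and the triplets are $|\alpha\rangle=\phi^\alpha|0\rangle$, with $\alpha=x,y,z$. Then $\phi^\alpha=|\alpha\rangle\langle0|+|0\rangle\langle\alpha|$ and $m^z=i(|y\rangle\langle x|-|x\rangle\langle y|)$, and cyclically. The leg coupling is $\frac J2(\boldsymbol\phi_i\cdot\boldsymbol\phi_{i+1}+\mathbf m_i\cdot\mathbf m_{i+1})$. Dropping a constant, we have

$$H=J'\sum_\alpha N_\alpha+\frac J2\sum_{(i,j)}\Big[\sum_\alpha\big(|\alpha0\rangle\langle0\alpha|+|\alpha\alpha\rangle\langle00|+\text{h.c.}\big)+\sum_{\alpha\ne\gamma}\big(|\alpha\gamma\rangle\langle\gamma\alpha|-|\alpha\alpha\rangle\langle\gamma\gamma|\big)\Big]. \tag{5}$$

Here $N_\alpha$ counts the triplets of flavor $\alpha$. The pair $(i,j)$ runs over $(i,i+1)$, and on a ring also over $(L,1)$.

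A basis state is a word $\eta$ in the letters $0,x,y,z$. The parities $p=(N_x,N_y,N_z)\bmod2$ are conserved. We write $E(p)$ for the lowest energy in the sector $p$, and $|p|$ for the number of odd entries.

The signs in Eq. (5) can be removed by a transformation of the Kennedy-Tasaki type.[5] Order the triplet letters as $x<y<z$. Let $\mathrm{inv}(\eta)$ be the number of pairs of triplet letters that appear in $\eta$ in decreasing order. We multiply $|\eta\rangle$ by $(-1)^{\mathrm{inv}(\eta)}$, and by $(-1)^i$ for each rung $i$ that holds a triplet.

On a pair $(i,i+1)$ the first factor reverses the sign of the exchange term only. The second reverses the signs of the hopping and pair-creation terms only. The result is

$$\tilde H=J'\sum_\alpha N_\alpha-\frac J2\sum_{(i,j)}\sum_{a\ne b}\big(|ab\rangle\langle ba|+|aa\rangle\langle bb|\big), \tag{6}$$

where $a$ and $b$ run over all four letters. Note that $\tilde H$ is symmetric under permutations of $x,y,z$.

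The pair $(L,1)$ of a ring needs a separate check. The second factor acts as before, since $L$ is even. Moving a letter $\alpha$ between the two ends, or inserting or removing $\alpha\alpha$ there, gives an extra change of $\mathrm{inv}$. Modulo 2, this change is the number of triplets of other flavors on the rungs $2,\dots,L-1$. In the sector $p=0$ that number is even, except for the exchange term. There it is odd for each of the two letters, and the two changes cancel.

Thus $H$ is equivalent to $\tilde H$ on an open ladder, and in the sector $p=0$ of a ring. In every sector the two matrices have the same diagonal, and their off-diagonal elements have the same moduli. Replacing a wave function by its modulus therefore gives

$$E(0)=\tilde E(0),\qquad E(p)\ge\tilde E(p). \tag{7}$$

The terms of Eq. (6) can permute the letters arbitrarily and turn two equal letters into $00$. Hence $\tilde H$ is irreducible in each sector. By the Perron-Frobenius theorem, for any word $\eta$ in the sector $p$,

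$$\tilde E(p)=-\lim_{\beta\to\infty}\beta^{-1}\ln\langle\eta|e^{-\beta\tilde H}|\eta\rangle. \tag{8}$$

We now single out the flavor $x$. A rung is *active* if it holds $0$ or $x$, and *frozen* if it holds $y$ or $z$. The *background* specifies the frozen rungs and their letters. Define Jordan-Wigner operators by

$$c_i=\sigma_i\,|0\rangle\langle x|_i,\qquad \sigma_i=\prod_{k<i}\big(1-2|x\rangle\langle x|_k\big). \tag{9}$$

They preserve the background and anticommute on different rungs. They are canonical fermion operators on active rungs, and they vanish on frozen rungs. Consider

$$H^F=H_0-\frac J2\sum_X X,\qquad H_0=J'\sum_\alpha N_\alpha-\frac J2\sum_{(i,j)}\big(c_i^\dagger c_j+c_i^\dagger c_j^\dagger+\text{h.c.}\big). \tag{10}$$

The *events* $X$ on a pair $(i,j)$ are the following operators and their adjoints, with $f=y,z$:

$$X=Y+c_j^\dagger Yc_i,\qquad Y=|f0\rangle\langle0f|, \tag{11a}$$

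$$X=Y(1+c_jc_i),\qquad Y=|ff\rangle\langle00|, \tag{11b}$$

$$X=|yz\rangle\langle zy|\quad\text{or}\quad X=|yy\rangle\langle zz|. \tag{11c}$$

On a pair $(i,i+1)$ the strings $\sigma$ cancel, and Eq. (10) reproduces Eq. (6) term by term. On $(L,1)$ the terms with two fermion operators acquire the factor $(-1)^{N_x+1}$. So $H^F=\tilde H$ on an open ladder, and on a ring whenever $N_x$ is odd.

Finally we expand in the events. The Dyson series converges absolutely and reads

$$e^{-\beta H^F}=\sum_{\text{histories}}U(\beta,0). \tag{12}$$

A *history* consists of an initial background and a sequence of events with their times, which are integrated over. It fixes the background at every time. The operator $U(t',t)$ is the ordered product, on that background, of the factors $e^{-sH_0}$ and $\frac J2X$ between $t$ and $t'$. The same expansion of $e^{-\beta\tilde H}$ gives operators $\tilde U$. Their matrix elements are nonnegative and bound those of $U$ in modulus.

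## III. THE DISSIPATION INEQUALITY

Fix a history and two real vectors $|\psi\rangle$ and $|\psi'\rangle$. Inserting one fermion operator at time $t$ defines the real amplitudes

$$u_i(t)=\langle\psi'|U(t_2,t)\,c_i\,U(t,t_1)|\psi\rangle,\qquad v_i(t)=\langle\psi'|U(t_2,t)\,c_i^\dagger\,U(t,t_1)|\psi\rangle. \tag{13}$$

They vanish on frozen rungs. The equations of motion and matching conditions below are linear, so they and their consequences also hold for traces.

Between two events the background is fixed, and

$$H_0=\text{const}+\sum_{i,j}h_{ij}c_i^\dagger c_j+\frac12\sum_{i,j}q_{ij}\big(c_i^\dagger c_j^\dagger+c_jc_i\big). \tag{14}$$

The sums run over active rungs. The real matrix $q$ is antisymmetric. The matrix $h$ has $J'$ on the diagonal and $-J/2$ between neighbors. It is a principal submatrix of the one-triplet hopping matrix of the whole ladder, so $h\ge\delta$, where $\delta\equiv J'-J$.

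The commutators $[H_0,c_i]$ and $[H_0,c_i^\dagger]$ give

$$\dot u=-hu-qv,\qquad \dot v=hv+qu. \tag{15}$$

We introduce the indefinite form

$$I(t)=\sum_i\big[u_i(t)^2-v_i(t)^2\big]. \tag{16}$$

Since $u\cdot qv+v\cdot qu=0$, pair creation drops out of its derivative:

$$\dot I=-2\,(u\cdot hu+v\cdot hv). \tag{17}$$

The essential point is that $I$ does not jump at an event. An event on $(i,j)$ commutes with $c_k$ and $c_k^\dagger$ for $k\ne i,j$, so only the rungs $i$ and $j$ matter. In Eq. (11c) both stay frozen. For Eq. (11a) we have

$$c_jX=Yc_i=Xc_i,\qquad c_j^\dagger X=c_j^\dagger Y=Xc_i^\dagger. \tag{18}$$

The pair $(u_i,v_i)$ is thus carried unchanged to rung $j$. For Eq. (11b) we have

$$Xc_i=Yc_i=-Xc_j^\dagger,\qquad Xc_j=Yc_j=Xc_i^\dagger. \tag{19}$$

Just before this event $u_i=-v_j$ and $u_j=v_i$, so the two rungs together contribute zero to $I$. Just after it they are frozen and again contribute zero. The adjoint events follow by taking adjoints of Eqs. (18) and (19).

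Therefore $I$ is continuous, and for every history

$$\dot I\le-2\delta\,\big(|u|^2+|v|^2\big)\le-2\delta\,|I|\qquad(\delta\ge0). \tag{20}$$

There is also a local version. Suppose that two rungs stay frozen during some time interval. Then Eq. (17) and continuity hold separately for the part of $I$ between them, because neither $h$ nor $q$ nor any event connects that part to the rest.

## IV. RESULTS FOR THE HEISENBERG LADDER

### A. Spin gap for $J<J'$

Let $\delta\ge0$, and let $p$ be a nonempty sector with $N_x$ odd. It contains a word $\eta'$ with exactly one letter $x$, say on rung $k$. Replacing this letter by $0$ gives a word $\eta$ in the sector $p-(1,0,0)$, and $|\eta'\rangle=c_k^\dagger|\eta\rangle$.

We use Eq. (13) on $[0,\beta]$ with $\psi=\eta'$ and $\psi'=\eta$. Since $\eta$ contains no $x$,

$$u_i(0)=\delta_{ik}\,\zeta,\qquad v_i(\beta)=0,\qquad \zeta\equiv\langle\eta|U(\beta,0)|\eta\rangle. \tag{21}$$

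Hence $I(0)\le\zeta^2$ and $I(\beta)=|u(\beta)|^2$. Equation (20) now gives

$$\big|\langle\eta'|U(\beta,0)|\eta'\rangle\big|=|u_k(\beta)|\le e^{-\beta\delta}|\zeta|. \tag{22}$$

We sum over histories. On the left $N_x$ is odd, so $H^F=\tilde H$. On the right $|\zeta|\le\langle\eta|\tilde U|\eta\rangle$. Thus

$$\langle\eta'|e^{-\beta\tilde H}|\eta'\rangle\le e^{-\beta\delta}\,\langle\eta|e^{-\beta\tilde H}|\eta\rangle. \tag{23}$$

By Eq. (8), making $N_x$ odd raises $\tilde E$ by at least $\delta$, whatever the other two parities are. The same holds for $y$ and $z$. With Eq. (7) we obtain

$$E(p)\ \ge\ E(0)+|p|\,(J'-J). \tag{24}$$

In particular $E(0)$ is the ground state energy. A rotation by $\pi$ about the $z$ axis equals $(-1)^{N_x+N_y}$. Every multiplet of nonzero spin has a member with $S^z_{\rm tot}=1$, and this member has no component in the sector $p=0$. This proves Eq. (2).

The proof uses the couplings only through the lower bound on $h$. For an open ladder it therefore gives $\Delta\ge J'-J\cos[\pi/(L+1)]$.

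It also covers the spin-1 chain $J\sum_i\mathbf S_i\cdot\mathbf S_{i+1}+D\sum_i(S_i^z)^2$. Call the state with $S^z=0$ the letter $0$, and multiply the other two Cartesian basis states by $i$. The Hamiltonian becomes Eq. (5) without the letter $z$, with $J'\to D$ and $J\to2J$. For $D>2J$, every state with odd $S^z_{\rm tot}$ thus lies at least $D-2J$ above the ground state.

### B. Susceptibility

A gap on finite ladders does not by itself bound $\chi$ uniformly in $L$, since the number of excited states grows with $L$. We therefore apply Eq. (20) directly to the thermal trace of an open ladder. As $S^z_{\rm tot}$ is conserved,

$$\chi=\frac{\beta}{2L}\sum_{i,j}C_{ij},\qquad C_{ij}=\frac1Z\,\mathrm{Tr}\big[e^{-\beta H/2}m_j^z\,e^{-\beta H/2}m_i^z\big], \tag{25}$$

where $Z=\mathrm{Tr}\,e^{-\beta H}$. For matrix units $O$ on rung $i$ and $O'$ on rung $j$, define

$$\Gamma(O',O)=\mathrm{Tr}\big[e^{-\beta\tilde H/2}O'e^{-\beta\tilde H/2}O\big]\ge0. \tag{26}$$

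Suppose that each of $O$ and $O'$ has the form $|x\rangle\langle b|$ or $|b\rangle\langle x|$ for some $b\ne x$. Let a bar denote the replacement of $x$ by $0$. We will show that

$$\Gamma(O',O)\le e^{-\beta\delta/2}\,\Gamma(\bar O',\bar O). \tag{27}$$

Put $R=\sigma_i\bar O$, so that $O=c_i^\dagger R$ or $O=Rc_i$. Define $R'$ from $O'$ in the same way. Fix the histories in the two halves of the trace, with operators $U_1$ and $U_2$, and set

$$A=\mathrm{Tr}[U_2O'U_1O],\qquad \zeta=\mathrm{Tr}[U_2R'U_1R].$$

We define $u$ and $v$ by inserting a fermion operator into $\mathrm{Tr}[U_2R'U_1O]$. Equation (20) holds on the time circle except at $t=0$ and $t=\beta/2$. At these times the amplitudes on the other rungs change at most by a sign, so we need to look only at rung $i$ and rung $j$, respectively.

At $t=0$ there are two cases. If $O=|x\rangle\langle b|$, then $c_iO=R$ and $c_i^\dagger O=Oc_i^\dagger=0$. The jump of $I$ is $\zeta^2-u_i(\beta^-)^2$. If $O=|b\rangle\langle x|$, then $Oc_i^\dagger=R$ and $c_iO=Oc_i=0$. The jump is $\zeta^2-v_i(0^+)^2$. In both cases it is at most $\zeta^2$.

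At $t=\beta/2$ we have $c_jR'=R'c_j^\dagger=0$. The jump of $I$ is then $-u_j(\beta/2^-)^2-v_j(\beta/2^+)^2$. One of these two amplitudes equals $A$, so the jump is at most $-A^2$.

By Eq. (20), the function $e^{2\delta\min(t,\beta-t)}I(t)$ is nonincreasing at all other times. Its total change around the circle is zero, so $e^{\beta\delta}A^2\le\zeta^2$. Since $|\zeta|\le\mathrm{Tr}[U_2\bar O'U_1\bar O]$, the sum over histories gives Eq. (27).

The transformation from $H$ to $\tilde H$ changes only signs. Hence $Z|C_{ij}|$ is at most a sum of four terms $\Gamma(O',O)$, in which each operator is $|x\rangle\langle y|$ or $|y\rangle\langle x|$. We apply Eq. (27) first to the flavor $x$ and then to the flavor $y$. Both operators become $|0\rangle\langle0|$, for which $\Gamma\le Z$. Thus

$$|C_{ij}|\le4e^{-\beta\delta}. \tag{28}$$

To sum over $j$ we also need decay in $r=|i-j|$. This follows from the complex rotation of McBryan and Spencer, in the quantum form of Koma and Tasaki.[14] By isotropy, $2ZC_{ij}=\mathrm{Tr}[e^{-\beta H/2}m_j^-e^{-\beta H/2}m_i^+]$. Conjugate all four factors by $\exp(\sum_k\theta_km_k^z)$, where $\theta_k$ increases by $\theta$ per rung from $i$ to $j$ and is constant on either side.

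This produces a factor $e^{-\theta r}$. The Hermitian part of $H$ changes by an operator of norm at most $Jr(\cosh\theta-1)$. We use the Cauchy-Schwarz inequality, $\|m^\pm\|=\sqrt2$, and the inequality[15] $\mathrm{Tr}\,e^{B}e^{B^\dagger}\le\mathrm{Tr}\,e^{B+B^\dagger}$, valid for any square matrix $B$. They give

$$|C_{ij}|\le e^{-r[\theta-\beta J(\cosh\theta-1)]}\le e^{-r/[2(1+\beta J)]}. \tag{29}$$

In the last step we chose $\theta=1/(1+\beta J)$ and used $\cosh\theta-1\le\theta^2/[2(1-\theta)]$.

We now take the smaller of Eqs. (28) and (29), and bound the sum over $r\ge1$ by an integral. The result is

$$\chi\le2\beta\,\big[1+4(1+\beta J)(1+\beta\delta)\big]\,e^{-\beta\delta}. \tag{30}$$

Since $J+\delta=J'$, this implies Eq. (3). The activation energy is the same as in Eq. (2). The prefactor is larger than the $T^{-1/2}$ of the magnon gas.[1]

### C. Spin gap at the isotropic point

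At $J=J'$ the bound $h\ge\delta$ gives no decay. The lowest eigenvalue of $h$ is still positive between two frozen rungs, and we show that such rungs are frequent enough to produce a gap. By Eq. (2) it suffices to treat $0.99J'\le J\le J'$.

We take $\eta=\Omega$, the word with singlets on all rungs of the ring. The weights $\langle\Omega|\tilde U|\Omega\rangle$, once normalized, define a probability measure on histories. A rung is frozen exactly when $(m_i^x)^2=1$, that is, when its two spins are parallel in the $S^x$ basis. These projectors are not affected by the sign transformation. The joint law of the frozen rungs at all times can therefore be computed from Eq. (1).

We do this in the loop representation of Aizenman and Nachtergaele,[16] which reads as follows. *Bridges* are placed on each leg or rung bond by a Poisson process on $[0,\beta]$, with rate $J/2$ or $J'/2$ respectively. A loop runs along the time direction. When it meets a bridge, it crosses the bond and reverses direction. At $t=0$ and $t=\beta$ it crosses the rung and reverses. The Poisson measure is reweighted by a factor 2 per loop. Each loop carries an independent fair sign, which is the staggered value of $2S^x$ along it.

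Fix $\tau$ by $e^{-7J'\tau}=2/3$, and let $\beta=(M+17)\tau$ with $M$ a large integer. A *post* is a pair $(i,n)$ of a rung $i\in\{3,6,\dots,3\lfloor L/3\rfloor\}$ and a level $n\in\{2,\dots,M+2\}$. Its window is $W_n=[(n-1)\tau,(n+1)\tau]$. The post is a *wall* if no bridge touches rung $i$ during $W_n$ and the two spins of the rung are parallel. A wall is frozen throughout its window.

*Walls are frequent.* We claim that for every set $S$ of posts

$$P(\text{no wall in }S)\le(1-\rho)^{|S|},\qquad \rho=1/500. \tag{31}$$

Let $(i,n)$ be a post of highest level in $S$. Let $S'$ be $S$ without this post, and let $S''$ be $S'$ without $(i,n-1)$ and $(i,n-2)$. Condition on the absence of walls in $S''$. This forces equal signs on the loops through the two sites of each post of $S''$ that no bridge touches. The bridges then have weight $2^\kappa$, where $\kappa$ counts the clusters of loops joined in this way.

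Consider bridges between sites of the rungs $i-2,\dots,i+2$ at times later than $(n-2)\tau$. They touch no post of $S''$. Adding one reconnects two strands, and so changes $\kappa$ by at most one. If a set of such bridge positions has Poisson mean $\lambda$, summing over its bridges multiplies the weight by at most $e^{2\lambda}$. A set of total duration $s$ is therefore empty with probability at least $e^{-J's}$.

Let $e=\{a,b\}$ be one of the four leg bonds with a site $a$ on rung $i$, and let $a'$ be the other site of that rung. Let $F_e$ be the set of configurations with the following three properties.

1. There are bridges on $e$ at $t_1=(n-1)\tau-s$ and $t_2=(n+1)\tau+s'$, with $0<s<\tau$ and $0<s'<14\tau$.
2. No other bridge touches $a$ or $b$ during $[t_1,t_2]$.
3. No bridge touches $a'$ during $[t_1,(n+1)\tau]$.

Five bonds touch $a$ or $b$, and two more touch $a'$. The excluded positions thus have total duration $7s+14\tau+5s'$. When they are empty, inserting the first bridge lowers $\kappa$ by at most one. Inserting the second raises $\kappa$ by one, because it closes an isolated loop through $a$ and $b$. Hence the conditional probability satisfies

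$$P(F_e)\ge\frac{J^2}{4}\,e^{-14J'\tau}\int_0^\tau e^{-7J's}ds\int_0^{14\tau}e^{-5J's'}ds'=\Big(\frac J{J'}\Big)^2\,\frac{1-(2/3)^{10}}{945}>\frac1{1000}. \tag{32}$$

The four sets $F_e$ are disjoint, since $e$ carries the last bridge that touches rung $i$ before $W_n$. In $F_e$ the sign of the isolated loop makes $(i,n)$ a wall with probability ½. Moreover the bridge at $t_1$ prevents $(i,n-1)$ and $(i,n-2)$ from being walls. Removing the conditioning, we find

$$P\big(\text{wall at }(i,n),\text{ none in }S'\big)\ge\rho\,P(\text{no wall in }S'')\ge\rho\,P(\text{no wall in }S').$$

Equation (31) follows by induction on $|S|$.

*Walls cause decay.* The rungs that carry posts divide the ring into $\lfloor L/3\rfloor$ *segments*, each of length at most 5. The walls of level $n$ divide it into *cells*. A cell $C$ consists of $g(C)$ consecutive segments, and its $g(C)-1$ interior posts are not walls.

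A cell has length $\ell\le5g(C)$. During its window the restriction of $h$ to its interior is at least $J'-J\cos(\pi/\ell)\ge4J/\ell^2$. It is therefore at least

$$\mu(C)=\frac{4J}{25\,g(C)^2}. \tag{33}$$

If a level has no wall, its only cell is the whole ring, and we set $\mu(C)=0$.

Join two cells $C,C'$ of consecutive levels if they share a segment, and give this link the length $\tau\max\{\mu(C),\mu(C')\}$. Let $d$ be the distance in the resulting graph from level 2 to level $M+2$. Let $\varphi(C)$ be the smaller of $d$ and the distance of $C$ from level 2.

We use $\varphi$ as an exponential weight, in the manner of Combes and Thomas.[17] During $[n\tau,(n+1)\tau]$ the walls of both levels $n$ and $n+1$ are frozen. Each stretch of rungs between these walls lies in a cell $C$ of level $n$ and in a linked cell $C'$ of level $n+1$. We multiply its contribution to $I$ by $e^{2\varphi(t)}$, where $\varphi(t)$ interpolates linearly from $\varphi(C)$ to $\varphi(C')$.

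On this stretch $|\dot\varphi|\le\max\{\mu(C),\mu(C')\}\le h$. The local version of Eq. (17) shows that the weighted sum is nonincreasing. It is continuous at the times $n\tau$, where each active rung has the same weight from both sides. The weight equals 1 at $t=2\tau$ and $e^{2d}$ at $t=(M+2)\tau$. Before and after these times we use $\dot I\le0$. Equation (22) is thus replaced by $|u_k(\beta)|\le e^{-d}|\zeta|$.

This bound holds for every history in which the walls are frozen during their windows. We may therefore average it in the loop representation:

$$\langle\eta'|e^{-\beta\tilde H}|\eta'\rangle\le\langle\Omega|e^{-\beta\tilde H}|\Omega\rangle\;\mathbb E\big[e^{-d}\big]. \tag{34}$$

*The distance is proportional to $M$.* A shortest path can be chosen without repeated cells, and it has at least $M$ links. Let $C_1,\dots,C_M$ be the cells reached by its first $M$ links. Write $g_s=g(C_s)$ and $G=\sum_sg_s$. Set $g_0=12000$ and $\mu_0=4J/(25g_0^2)$. Convexity of $g^{-2}$ gives

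$$\mu(C)\ge\mu_0\,\big[3-2g(C)/g_0\big]. \tag{35}$$

This also holds for a level without walls, because $L\ge54000$ makes the right side nonpositive there. So $d\ge\mu_0\tau M$ unless $G>g_0M$.

We bound the probability of this exception by counting paths. There are at most $(eG/M)^M$ sequences $g_1,\dots,g_M$ with sum $G$. The first cell has at most $L$ positions. Given $C_s$, the next cell has two possible levels and at most $g_s+g_{s+1}$ positions. By the inequality of arithmetic and geometric means, this leaves at most $L(4G/M)^M$ paths for each sequence.

Distinct cells have distinct interior posts, so each path requires $G-M$ specified posts not to be walls. With $\bar g=G/M$, Eq. (31) gives

$$P(d<\mu_0\tau M)\le L\sum_{G>g_0M}\big[4e\,\bar g^2e^{-\rho(\bar g-1)}\big]^M\le L\sum_{G>g_0M}e^{-G/6000}\le6000\,L\,e^{-2M}. \tag{36}$$

The middle step uses $\ln(4e\bar g^2)-\rho(\bar g-1)\le-\bar g/6000$. At $\bar g=g_0$ the left side is below $21.2-23.9$ and the right side is $-2$. For larger $\bar g$ the left side decreases faster.

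We insert Eq. (36) into Eq. (34) and let $M\to\infty$ at fixed $L$. Since $\mu_0\tau<2$, Eq. (8) yields $\tilde E(1,0,0)\ge E(0)+\mu_0$. By Eq. (23) and the flavor symmetry, no sector with $p\ne0$ has a smaller $\tilde E$. Together with Eq. (7), this gives

$$\Delta\ge\mu_0=\tfrac{10}{9}\times10^{-9}J>10^{-9}J', \tag{37}$$

which completes the proof of Eq. (4).

## V. CONCLUSIONS

Each triplet flavor of the Heisenberg ladder is a free fermion in the background formed by the other two. The form $I$ is unaffected by pair creation and by every interaction between flavors, so its decay is governed by the one-triplet hopping matrix alone. As a result, first-order strong-coupling theory is a lower bound on the spin gap throughout $J<J'$. It also bounds the activation energy of the susceptibility, uniformly in the length.

At $J=J'$ the frozen rungs supply an explicit gap. Our estimate uses only those that persist for a fixed time, and it does not come close to the value $0.5J$ of Ref. [1]. A bound of the right size there would presumably have to use the constraint (19), which forces the amplitudes to differ on neighboring rungs whenever a frozen pair is created. We have not obtained a uniform bound for $J>J'$, or for the singlet excitations in the sector $p=0$.

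---

[1] M. Troyer, H. Tsunetsugu and D. Würtz, Phys. Rev. B **50**, 13515 (1994).

[2] T. Barnes, E. Dagotto, J. Riera and E. S. Swanson, Phys. Rev. B **47**, 3196 (1993).

[3] S. R. White, R. M. Noack and D. J. Scalapino, Phys. Rev. Lett. **73**, 886 (1994).

[4] D. G. Shelton, A. A. Nersesyan and A. M. Tsvelik, Phys. Rev. B **53**, 8521 (1996).

[5] T. Kennedy and H. Tasaki, Commun. Math. Phys. **147**, 431 (1992).

[6] D. A. Yarotsky, Commun. Math. Phys. **261**, 799 (2006).

[7] OpenAI, "The periodic spin-one Haldane gap", preprint (2026), github.com/openai/math.

[8] S. Lu, "Bridging Gaps with Tensor Networks: From the Haldane Gap and Beyond", arXiv:2611.11049.

[9] T. Grover, "Extensions of the Haldane gap proof: higher dimensions, near degeneracy, fermions and tensor-network states", arXiv:2611.07400.

[10] A. Glazman and I. Manolescu, "Exponential decay in the loop $O(n)$ model: $n>1$, $x<1/\sqrt3+\varepsilon(n)$", arXiv:1810.11302.

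[11] M. Lis, "Phase transition free regions in the Ising model via the Kac-Ward operator", arXiv:1306.2253.

[12] Z.-C. Wei, "Semigroup approach to the sign problem in quantum Monte Carlo simulations", arXiv:1712.09412.

[13] S. Gopalan, T. M. Rice and M. Sigrist, Phys. Rev. B **49**, 8901 (1994).

[14] O. A. McBryan and T. Spencer, Commun. Math. Phys. **53**, 299 (1977); T. Koma and H. Tasaki, Phys. Rev. Lett. **68**, 3248 (1992).

[15] D. S. Bernstein, SIAM J. Matrix Anal. Appl. **9**, 156 (1988).

[16] M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994).

[17] J. M. Combes and L. Thomas, Commun. Math. Phys. **34**, 251 (1973).

TABLE I. Lower bounds for long rings, in units of $J$. The computer-assisted bounds of Ref. [8] apply to all excitations. Ours apply to nonzero spin for the ladder and to odd $S^z_{\rm tot}$ for the chain. The last column is quoted from the literature.

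| model | Ref. [8] | this work | numerical estimate |
|---|---|---|---|
| ladder, $J'=4J$ | 1.1024 | 3 | 3.138 (Ref. [8]) |
| ladder, $J'=J$ | not treated | $10^{-9}$ | 0.504 (Ref. [3]) |
| spin-1 chain, $D=4J$ | 0.8994 | 2 | 2.269 (Ref. [8]) |
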